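\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}

\title{Rigidity for Riemannian products\\ without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider compactly supported changes of the metric on a product of two
complete simply connected manifolds without conjugate points. We show that
every such change creates conjugate points, unless it comes from a
diffeomorphism. This removes the Euclidean factor from a theorem of Croke and
Kleiner. The same argument proves Michel's boundary rigidity conjecture for
all simple domains in products, and in warped products with fibre of dimension
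at least two. We need no curvature condition, convex foliation or analyticity,
and the two metrics are not assumed to be close.
\end{abstract}

\section{Introduction}

E.~Hopf's theorem on tori without conjugate points \cite{H} has a non-compact
counterpart: a metric on $\R^n$ which is Euclidean outside a compact set and
has no conjugate points is flat. This is due to Green and Gulliver \cite{GG}
for $n=2$ and to Croke \cite{C} for all $n$. The hyperbolic space has no such
rigidity, because negative curvature survives small perturbations. Croke and
Kleiner \cite{CK} found, however, that rigidity persists for products with a
line. This leaves the question whether the line is needed, or whether every
product is rigid.

The question is tied to Michel's conjecture \cite{M} that a simple metric is
determined by the distances between boundary points. The conjecture is known
for surfaces \cite{PU}. In higher dimensions the known cases include flat and
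almost flat metrics \cite{G,BI}, products with a line \cite{CK}, and, by the
work of Stefanov, Uhlmann and Vasy \cite{SUV}, metrics with a strictly convex
foliation. The last result applies to products whose factors have no focal
points, but the absence of conjugate points does not supply its hypothesis.
The linearised problem was solved very recently for all simple manifolds
\cite{T}. By \cite{SU1} this gives uniqueness among nearby metrics.

In this paper we answer the question: all products are rigid. We also prove
Michel's conjecture for products and for warped products with fibre of
dimension at least two. To our knowledge both results are new. The general
case of Michel's conjecture is not settled here.

\section{Main Results}

All manifolds are connected and all metrics are of class $C^\infty$.

\begin{theorem}\label{T1}
Let $N_1,N_2$ be complete simply connected Riemannian manifolds without
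conjugate points, $\dim N_1\ge2$, $\dim N_2\ge1$, and let $g_0$ be the product
metric on $N=N_1\times N_2$. Let $g$ be a metric on $N$ which equals $g_0$
outside a compact set and has no conjugate points. Then $\varphi^*g=g_0$ for a
diffeomorphism $\varphi$ which is the identity outside a compact set.
\end{theorem}

\begin{remark}
The only product left out is the Euclidean plane, which is covered by
\cite{GG}.
\end{remark}

Recall that a compact Riemannian manifold is {\em simple} if its boundary is
strictly convex and the exponential map at every point is a diffeomorphism
from its domain onto the manifold. A {\em warped product} $B\times_\lambda Y$
is the manifold $B\times Y$ with the metric $g_B+\lambda^2g_Y$, where
$\lambda$ is a positive function on $B$. The factors need not be complete.

\begin{theorem}\label{T2}
Let $(M,g_0)$ be a simple domain in a warped product $B\times_\lambda Y$ with
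$\dim B\ge1$ and $\dim Y\ge2$. Let $g$ be any simple metric on $M$ with the
same distances between boundary points. Then $\varphi^*g=g_0$ for a
diffeomorphism $\varphi$ of $M$ which fixes $\partial M$ pointwise.
\end{theorem}

\begin{remark}
The preprint \cite{T} is used only in Theorem \ref{T2}, and only when
$\lambda$ is non-constant and $\dim B\ge2$.
\end{remark}

What the two situations share is a large family of totally geodesic
submanifolds. Call an $n$-dimensional manifold $(N,g_0)$ without boundary
{\em normal} if the map $(x,v)\mapsto(x,\exp_xv)$ is a diffeomorphism from its
domain in $TN$ onto $N\times N$. Such a manifold is diffeomorphic to $\R^n$.
Let $E\subset TN$ be a distribution of rank $m$, where $1\le m\le n-2$. For a
unit vector $p\in T_xN$ orthogonal to $E$ define the {\em page}
$$
P(p)=\exp_x(E_x\oplus\R p),
$$
the exponential map being taken where it is defined. It is a submanifold of
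dimension $m+1$ and a closed subset of $N$. We call $E$ {\em axial} if every
page is totally geodesic and its tangent spaces contain $E$.

Let $K\subset N$ be compact and let $g$ be another metric on $N$. Denote by
$g_0^t$ and $g^t$ the geodesic flows on $T^*N\setminus0$. We say that $g$ has
{\em the same scattering on $K$} as $g_0$ if the following holds.
\begin{itemize}
\item $g=g_0$ outside $K$, and every geodesic of $g$ leaves $K$ in both
directions.
\item If the covectors $\xi,\xi'$ lie over $N\setminus K$ and $t\in\R$, then
$g^t\xi=\xi'$ if and only if $g_0^t\xi=\xi'$.
\end{itemize}
Both theorems will be deduced from the next one.

\begin{theorem}\label{T3}
Let $(N,g_0)$ be normal, let $E$ be axial, and let $g$ have the same
scattering on $K$ as $g_0$. Suppose that some page is disjoint from $K$, and
that one of the following holds:

{\rm(a)} $E$ is parallel;

{\rm(b)} $K$ lies in the interior of a simple domain $M'$ of $(N,g_0)$.

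\noindent
Then $\varphi^*g=g_0$ for a diffeomorphism $\varphi$ which is the identity
outside $K$.
\end{theorem}

The idea of the proof is to push a page through $K$. The two flows are
conjugate, and we measure how far the conjugacy is from preserving the fibres
of $T^*N$. Along each page this defect solves a linear equation, up to a
quadratic error. On the first page near which it could be non-zero it vanishes
to infinite order, and this allows us to absorb the error.

Several ingredients are borrowed. A linear estimate is combined with a
quadratic remainder in the local rigidity theorems of \cite{CDS,SU1}, and the
use of interpolation for this purpose is explained in \cite{SU2}. Continuation
along a family of geodesics is used for surfaces in \cite{S}. The integral
identity behind case (a) is a form of the Mukhometov--Pestov identity
\cite{Mu,PSU}, and the final iteration is De Giorgi's.

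\section{Proofs}

We begin by reducing the first two theorems to Theorem \ref{T3}.

\medskip
{\bf Proof of Theorem \ref{T1}}

The manifold $(N,g_0)$ is normal. The distribution $E=TN_2$ is parallel and
axial, with pages $\gamma\times N_2$, where $\gamma$ is a geodesic of $N_1$.
The metric $g$ is complete, so all geodesics of both metrics are minimising.
Denote the distances by $d_0$ and $d$.

Let $g=g_0$ outside a non-empty compact set $K_0$, and let $\Delta>0$ bound
its diameter in both metrics. The distance to $K_0$ is the same for both
metrics. Let $K$ be the closed $\Delta$-neighbourhood of $K_0$. A geodesic of
either metric through a point outside $K$ can meet $K_0$ on at most one side of
this point. We claim that
\begin{equation}\label{dist}
d(x,y)=d_0(x,y)\qquad\mbox{for all }x,y\notin K.
\end{equation}
The argument adapts the one for a Euclidean factor \cite{C,CK}. Every
$g_0$-geodesic lies in a product of two geodesics, which is an isometrically
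embedded Euclidean plane. If such a plane contains a point $q\in K_0$, then it
meets $K_0$ only within the disc of radius $\Delta$ about $q$. Put
$h=2\Delta$.

If the segment from $x$ to $y$ of one of the metrics misses $K_0$, it is a
geodesic of both, and (\ref{dist}) holds. So assume that both segments meet
$K_0$.

Take a plane as above with $x=(0,0)$ and $y=(L,0)$, where $L=d_0(x,y)$. For
$T>0$ let $x'=(-T,h)$ and $y'=(L+T,h)$. The segments $x'y'$, $x'x$ and $yy'$
miss $K_0$. Hence
$$
L+2T=d(x',y')\le d(x,y)+2\sqrt{T^2+h^2},
$$
and letting $T\to\infty$ we get $d(x,y)\ge d_0(x,y)$.

Now prolong the $g$-segment $xy$ by $T\ge h$ at both ends, to points $x'',y''$.
The added pieces miss $K_0$, and $x'',y''$ are at distance at least $T$ from
$K_0$. If the $g_0$-segment $x''y''$ meets $K_0$ at a point $q$, we move $q$ by
the distance $h$ perpendicularly to the segment, within a plane as above. The
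resulting broken line stays at distance at least $h/\sqrt2>\Delta$ from $q$,
so it misses $K_0$. It is longer than the segment by at most $h^2/T$. Thus in
all cases
$$
d(x,y)+2T=d(x'',y'')\le d_0(x'',y'')+h^2/T\le d_0(x,y)+2T+h^2/T .
$$
This proves (\ref{dist}). The derivatives of the distance function give the
initial and final covectors of the connecting geodesic. So $g$ has the same
scattering on $K$ as $g_0$.

It remains to find a page missing $K$. Let $K_1$ be the projection of $K$ to
$N_1$, and take $x\in N_1$ whose distance from $K_1$ exceeds
$\mathrm{diam}\,K_1$. The unit vectors at $x$ whose rays meet $K_1$ form a
closed set $A$ with $A\cap(-A)=\emptyset$. The unit sphere is connected, so it
is not covered by $A$ and $-A$. Hence some geodesic $\gamma$ through $x$ misses
$K_1$, and $\gamma\times N_2$ misses $K$. Theorem \ref{T3}(a) applies. $\Box$

\medskip
{\bf Proof of Theorem \ref{T2}}

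Simplicity is an open condition. So we can choose slightly larger simple
domains with $M\subset\mathrm{int}\,M'$ and $M'\subset N=\mathrm{int}\,M''$.
Then $(N,g_0)$ is normal. By uniqueness of geodesics, a geodesic which leaves
$M$ or $M'$ does not return to it.

Two simple metrics with the same boundary distances agree to infinite order on
the boundary, after one of them is pulled back by a diffeomorphism fixing the
boundary \cite{LSU}. So we may extend $g$ smoothly to $N$ by $g_0$. The
boundary distances and their derivatives determine the entry vector, the exit
vector and the length of every chord \cite{M}. Hence $g$ has the same
scattering on $K=M$ as $g_0$.

Let $E=TB$. A geodesic of a warped product projects to a reparametrised
geodesic of $Y$ or to a point. Therefore $B\times\gamma$ is an immersed totally
geodesic submanifold for every geodesic $\gamma$ of $Y$, and the pages are open
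pieces of such submanifolds. So $E$ is axial. It is parallel if $\lambda$ is
constant.

We claim that $E$ is tangent to $\partial M'$ at some point. Otherwise the
projection of the outer normal to $E$ never vanishes, and in a global frame of
$E$ it defines a map $\partial M'\to S^{m-1}$. For $x\in\mathrm{int}\,M'$, the
set $L=\exp_x(E_x)\cap M'$ is an $m$-disc tangent to $E$. On $\partial L$ our
map is the outer normal of $L$, so it is not homotopic to a constant there.
This is impossible, because $\partial L$ can be contracted in the
$(n-1)$-sphere $\partial M'$.

At such a point choose a unit vector $p\perp E$ tangent to $\partial M'$, using
$n-m\ge2$. Geodesics tangent to $\partial M'$ do not enter its interior, so
$P(p)$ misses $K$. Theorem \ref{T3} now gives $\varphi$; for constant $\lambda$
we use case (a). Being the identity outside $M$, the map $\varphi$ preserves
$M$ and fixes $\partial M$. $\Box$

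\medskip
{\bf Proof of Theorem \ref{T3}}

For $\xi\in T^*N\setminus0$ put
$$
\Psi(\xi)=g^{-t}g_0^t\xi ,
$$
where $t$ is any time for which $g_0^t\xi$ lies over $N\setminus K$. By the
scattering condition this is defined and does not depend on $t$. Exchanging
the two metrics gives the inverse map. Thus $\Psi$ is a homogeneous symplectic
diffeomorphism. It conjugates the flows, preserves the energy, and is the
identity over $N\setminus K$.

On the source we identify covectors with vectors by means of $g_0$. On the
target we use global coordinates $N\cong\R^n$. Write
$$
\Psi(x,v)=\bigl(Q(x,v),\Xi(x,v)\bigr)\in\R^n\times\R^n .
$$
A homogeneous symplectic map preserves the Liouville form, so
\begin{equation}\label{liouv}
\Xi\cdot dQ=g_0(v,dx).
\end{equation}
Fix a global orthonormal frame $e_1,\dots,e_m$ of $E$, and introduce
$$
\varphi(x)=Q(x,e_1(x)),\qquad Z=Q-\varphi,\qquad u=\Xi\cdot Z,\qquad
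f=\tfrac12(g_0-\varphi^*g).
$$
At this stage $\varphi$ is only a smooth map. The functions $Z$ and $u$ are
homogeneous in $v$ of degrees $0$ and $1$. All of $Z,u,f$ vanish over
$N\setminus K$. Our aim is to show that $Z\equiv0$.

Let $X$ be the geodesic vector field of $g_0$, and let $d_v$ denote the
differential along the fibres of $TN$.

\begin{lemma}\label{L1}
On the unit tangent bundle of $g_0$ we have
\begin{align}
d_vu&=Z\cdot d_v\Xi,\label{vert}\\
|Xu-f(v,v)|&\le C\left(|Z|^2+|XZ|^2\right).\label{quad}
\end{align}
\end{lemma}

Let $\cP$ be the manifold of unit vectors orthogonal to $E$. It is connected,
since $n-m\ge2$. Let $\mathcal G$ be the interior of the set of those $p\in\cP$
for which $Z$ vanishes on the unit tangent bundle $SP(p)$. Since $N$ is normal
and $K$ is compact, the condition $P(p)\cap K=\emptyset$ is open in $p$. All
such $p$ belong to $\mathcal G$, which is therefore non-empty. We shall prove
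that $\mathcal G$ is closed. Fix $p_0$ in its closure; we may assume that
$P(p_0)$ meets $K$.

We first parametrise the vectors tangent to the pages near $P(p_0)$. The vector
$p$ extends uniquely to a continuous unit field tangent to $P(p)$ and
orthogonal to $E$. For $w\in E\oplus\R p$ denote by $p\cdot w\in\cP$ the value
of this field at $\exp w$. A page is closed and totally geodesic, so it
contains every geodesic tangent to it. Hence $P(p\cdot w)=P(p)$. If
$\gamma_w(t)=\exp tw$, the map
$$
(p,w)\mapsto\bigl(p\cdot w,\,-\dot\gamma_w(1)\bigr)
$$
is thus a smooth involution. Consequently $(p,w)\mapsto p\cdot w$ is a
submersion onto $\cP$.

For $z\in\R^{m+1}$ write $z_p=z_1e_1+\dots+z_me_m+z_{m+1}p$ and
$\iota_p(z)=\exp z_p$. Choose a compact domain $D\subset\R^{m+1}$ with smooth
boundary, on which $\iota_{p_0}$ is defined, such that
$\iota_{p_0}^{-1}(K)\subset\mathrm{int}\,D$. In case (b) we take
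$\iota_{p_0}(D)=P(p_0)\cap M'$. This is a simple manifold, because the page is
the exponential image of a subspace at an interior point of $M'$ and is totally
geodesic. For $p$ near $p_0$ the map $\iota_p$ is defined on $D$, and
$\iota_p^{-1}(K)\subset\mathrm{int}\,D$. Take coordinates on $\cP$ centred at
$p_0$ and set
$$
\cX_r=\{|p|\le r\}\times D\times S^m .
$$
To $(p,z,\zeta)\in\cX_r$ we assign the unit vector $\zeta_q$, where
$q=p\cdot z_p$. For fixed $p$ this identifies $D\times S^m$ with the part of
$SP(p)$ over $\iota_p(D)$. In this way functions on $TN\setminus0$ become
smooth functions on $\cX_r$. Since the pages are totally geodesic, $X$ becomes
a smooth vector field on $\cX_r$.

Fibre derivatives can also be read on $\cX_r$. For a homogeneous function,
those tangent to the page are given by the function and its derivatives in
$\zeta$. For the others, let $\nu(q)\perp E\oplus\R q$ depend smoothly on
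$q\in\cP$. Then $\nu$ is a vector field on $\cP$ tangent to the fibres. By the
submersion property it lifts to a vector field $R$ in the variables $(p,z)$.
For any smooth function $h$ on $TN\setminus0$ we have
\begin{equation}\label{rot}
Rh=\zeta_{m+1}\,d_vh(\nu)\qquad\mbox{on }\cX_r .
\end{equation}
Finitely many such fields $\nu$ span the normal spaces of the pages.

The function $Z$ vanishes for $p$ in an open set which accumulates at $p_0$.
So all its derivatives on $\cX_r$ vanish at $p=p_0$, and
\begin{equation}\label{flat}
\varepsilon(r):=\max_{\cX_r}|Z|=O(r^k)\qquad\mbox{for every }k .
\end{equation}
By (\ref{rot}) and continuity in $\zeta$, we also have $d_vQ=d_vZ=0$ at
$p=p_0$. As $\Psi$ is a diffeomorphism, $d_v\Xi$ is invertible there. Fix
$r_0\le1$ so small that $d_v\Xi$ is invertible on $\cX_{r_0}$, that
$\varepsilon(r_0)\le1$, and that the next lemma holds for $|p|\le r_0$.

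For a function $u$ on $SP(p)$, let $u^\perp$ be what remains after subtracting,
on each fibre sphere, its $L^2$-projection to the linear functions.

\begin{lemma}\label{L2}
For all $p$ near $p_0$, with a constant independent of $p$,
$$
\|u^\perp\|_{L^2(SP(p))}\le C\,\|Xu-f(v,v)\|_{C^3(SP(p))}.
$$
\end{lemma}

To keep track of the lost derivatives, we say that a smooth function $h$ on
$\cX_{r_0}$ has {\em order} $a>0$ if for every $k$ and every $a'\in(0,a)$ there
is a constant $C$ such that
\begin{equation}\label{order}
\|h\|_{C^k(\cX_{r-\delta})}\le C\delta^{-C}\varepsilon(r)^{a'}
\qquad\mbox{whenever }0<\delta<r\le r_0 .
\end{equation}
The order is preserved by sums, by differentiation, and by multiplication with
smooth functions.

\begin{lemma}\label{L3}
Let $h$ be smooth on $\cX_{r_0}$.

{\rm(i)} If {\rm(\ref{order})} holds with
$\sup_{|p|\le r-\delta}\|h(p,\cdot)\|_{L^2(D\times S^m)}$ on the left, then $h$
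has order $a$.

{\rm(ii)} If $\zeta_{m+1}h$ has order $a$, then so does $h$.
\end{lemma}

We finish the proof of the theorem first and prove the three lemmas afterwards.

By Lemma \ref{L3}(i), $Z$ has order $1$, and hence so does $XZ$. By
(\ref{quad}) and Lemma \ref{L3}(i), the function $Xu-f(v,v)$ has order $2$. By
Lemmas \ref{L2} and \ref{L3}(i), the function $u^\perp$ has order $2$.

Write $u=u^\perp+\omega$, where $\omega$ is linear in $\zeta$, and extend all
three functions to $\zeta\in\R^{m+1}\setminus0$ homogeneously of degree one. At
$\zeta=(1,0,\dots,0)$ we have $Z=0$ by the definition of $\varphi$, so
$d_\zeta u=0$ there by (\ref{vert}). Thus $-\omega$ is the differential
$d_\zeta u^\perp$ at this point. It follows that $\omega$ has order $2$, and so
does $u$.

The components of $d_vu$ tangent to the page therefore have order $2$. The same
is true for the normal components, by (\ref{rot}) and Lemma \ref{L3}(ii). Since
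$d_v\Xi$ is invertible, (\ref{vert}) shows that $Z$ itself has order $2$. In
particular
\begin{equation}\label{iter}
\varepsilon(r-\delta)\le C\delta^{-C}\varepsilon(r)^{3/2}.
\end{equation}
By (\ref{flat}) we can choose $r$ so small that
$C(4/r)^C\varepsilon(r)^{1/2}\le4^{-C}$. Put
$\varepsilon_j=\varepsilon\bigl(r(1+2^{-j})/2\bigr)$. Then (\ref{iter}) gives
$$
\varepsilon_{j+1}\le C(4/r)^C\,2^{Cj}\varepsilon_j^{3/2},
$$
and by induction $\varepsilon_j\le4^{-Cj}\varepsilon_0$. Hence
$\varepsilon(r/2)=0$. The parts of the pages outside $\iota_p(D)$ miss $K$, so
$Z$ vanishes there too. Therefore $p_0\in\mathcal G$.

We conclude that $\mathcal G=\cP$. Every vector is tangent to a page, so
$Z\equiv0$, that is, $Q(x,v)=\varphi(x)$. Now (\ref{liouv}) reads
$d\varphi^T\,\Xi=g_0(v,\cdot)$ for all $v\ne0$. Hence $d\varphi$ is invertible
and $\Psi$ is the cotangent lift of $\varphi$. Since $\Psi$ is bijective and
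preserves the energy, $\varphi$ is an isometry from $g_0$ to $g$. It is the
identity outside $K$. $\Box$

\medskip
{\bf Proof of Lemma \ref{L1}}

By (\ref{liouv}) we have $\Xi\cdot d_vZ=\Xi\cdot d_vQ=0$, which gives
(\ref{vert}).

Let $H(q,\xi)=\frac12|\xi|_g^2$. Since $\Psi$ conjugates the flows,
$$
XQ=H_\xi(Q,\Xi),\qquad X\Xi=-H_q(Q,\Xi),\qquad H(Q,\Xi)=\tfrac12,\qquad
\Xi\cdot XQ=1 .
$$
Together with Taylor's formula this yields
\begin{align*}
Xu&=-H_q(Q,\Xi)\cdot Z+1-\Xi\cdot d\varphi(v)\\
  &=\tfrac12+H(\varphi,\Xi)-\Xi\cdot d\varphi(v)+O(|Z|^2).
\end{align*}
Completing the square at the point $\varphi(x)$, we obtain
$$
Xu=\tfrac12-\tfrac12|d\varphi(v)|_g^2
+\tfrac12\bigl|d\varphi(v)-H_\xi(\varphi,\Xi)\bigr|_g^2+O(|Z|^2).
$$
The first two terms are $f(v,v)$. In the third,
$$
d\varphi(v)-H_\xi(\varphi,\Xi)=-XZ+H_\xi(Q,\Xi)-H_\xi(\varphi,\Xi)=-XZ+O(|Z|).
$$
The constants are uniform over the compact set $K$, and both sides of
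(\ref{quad}) vanish elsewhere. $\Box$

\medskip
{\bf Proof of Lemma \ref{L2}}

Write $P=P(p)$ and $\rho=Xu-f(v,v)$. We use only that $u$ and $f$ are smooth
and supported over $K$.

{\em Case} (a). The unit field $b$ tangent to $P$ and orthogonal to $E$ is
parallel. So $P$ is locally a product with a line, and $b=\nabla t$ for a
function $t$ on $P$. We normalise $t$ to vanish at the foot point of $p$; then
it is bounded on $K\cap P$ uniformly in $p$.

Let $\Sigma$ be the bundle of unit vectors $\eta\in E$ over $P$. On $\Sigma$
consider the field $T$ of parallel translation along $b$ and the geodesic field
$G$. They commute and preserve the natural measure. Pull all functions back to
$\Sigma\times S^1$ by $v=\cos\theta\,b+\sin\theta\,\eta$, and put
$$
X=\cos\theta\,T+\sin\theta\,G,\qquad
X_\perp=-\sin\theta\,T+\cos\theta\,G,\qquad V=\partial_\theta .
$$
Here $X$ covers the geodesic field of $P$, and
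$$
[V,X]=X_\perp,\qquad[V,X_\perp]=-X,\qquad[X,X_\perp]=0 .
$$
These relations give $V(V^2+4)X=(VX+2X_\perp)(V^2+1)$. The operator $V(V^2+4)$
annihilates $f(v,v)$. Hence $\beta=(V^2+1)u$ satisfies
\begin{equation}\label{beta}
VX\beta+2X_\perp\beta=V(V^2+4)\rho .
\end{equation}
Integrating by parts in $L^2(\Sigma\times S^1)$, we find
\begin{align*}
\langle VX\beta,X_\perp\beta\rangle
&=\|X_\perp\beta\|^2+\langle XV\beta,X_\perp\beta\rangle
 =\|X_\perp\beta\|^2+\langle X_\perp V\beta,X\beta\rangle\\
&=\|X_\perp\beta\|^2+\|X\beta\|^2-\langle X_\perp\beta,VX\beta\rangle .
\end{align*}
So the scalar product of (\ref{beta}) with $X_\perp\beta$ gives
$$
\tfrac12\|X\beta\|^2+\tfrac52\|X_\perp\beta\|^2
=\langle V(V^2+4)\rho,X_\perp\beta\rangle .
$$
Since $T=\cos\theta\,X-\sin\theta\,X_\perp$, we get
$\|T\beta\|\le C\|\rho\|_{C^3}$. Also
$\|\beta\|^2=-2\langle t\beta,T\beta\rangle$, whence
$\|\beta\|\le C\|\rho\|_{C^3}$.

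Solving $(V^2+1)u=\beta$ from $\theta=0$, we obtain
$$
u(v)-(d_vu)_b(v)=\int_0^\theta\sin(\theta-s)\,\beta(\eta,s)\,ds ,
\qquad 0\le\theta\le\pi .
$$
The subtracted term is linear in $v$. The measure on the fibres of $SP$ is
$\sin^{m-1}\theta\,d\theta\,d\eta\le d\theta\,d\eta$. Therefore
$\|u^\perp\|\le C\|\beta\|$, as required.

{\em Case} (b). For $p$ near $p_0$, the metrics $\iota_p^*g_0$ are simple on
$D$ and on a slightly larger domain $D_1$. Every smooth symmetric 2-tensor on
$D$ splits as $f(v,v)=f^s(v,v)+X\alpha$, where $f^s$ is divergence free and
$\alpha$ is a 1-form vanishing on $\partial D$. Let $If(v)$ be the integral of
$f$ along the maximal geodesic through $v$. We use two known results.

First, on a simple manifold $If=0$ implies $f^s=0$. See \cite{PSU} for
dimension two and \cite{T} for all dimensions. Second, by Stefanov and Uhlmann
\cite{SU1}, if this implication holds for a simple metric, then
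$$
\|f^s\|_{L^2(D)}\le C\|I^*If\|_{H^2(D_1)},\qquad
I^*If(y)=\int_{S_yD_1}If(v)\,v\otimes v\,dv ,
$$
with one constant for all metrics in a $C^k$-neighbourhood of the given one,
for $k$ large.

In our situation $If(v)$ is the integral of $-\rho$ along the geodesic, because
$u$ has compact support. Hence $\|f^s\|_{L^2}\le C\|\rho\|_{C^2}$. The function
$u-\alpha$ vanishes over $\partial D$ and satisfies
$X(u-\alpha)=f^s(v,v)+\rho$. Integration along geodesics gives
$\|u-\alpha\|_{L^2}\le C\|\rho\|_{C^2}$. Finally
$\|u^\perp\|_{L^2}\le\|u-\alpha\|_{L^2}$, since $\alpha$ is linear in $v$.
$\Box$

\medskip
{\bf Proof of Lemma \ref{L3}}

(i) Let $|p_1|\le r-\delta$. Consider
$\tilde h(s,z,\zeta)=h(p_1+\delta s/2,z,\zeta)$ on the fixed domain
$\{|s|\le1\}\times D\times S^m$. Each $C^l$-norm of $\tilde h$ is bounded
independently of $p_1$ and $\delta$. By the hypothesis, used with $\delta/2$,
its $L^2$-norm is at most $C\delta^{-C}\varepsilon(r)^{a'}$. Given $k$ and
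$\kappa\in(0,1)$, the Sobolev and interpolation inequalities give
$$
\|\tilde h\|_{C^k}\le C\|\tilde h\|_{L^2}^{1-\kappa}\|\tilde h\|_{C^l}^{\kappa}
$$
for $l$ large. Scaling back costs a factor $(2/\delta)^k$. Since $a'<a$ and
$\kappa$ are arbitrary, $h$ has order $a$.

(ii) The function $\zeta_{m+1}h$ vanishes on the equator $\zeta_{m+1}=0$ of
$S^m$. The mean value theorem along meridians gives
$\|h\|_{C^0(S^m)}\le C\|\zeta_{m+1}h\|_{C^1(S^m)}$ for each $(p,z)$. Now apply
(i). $\Box$

\section{Some Open Problems}

We end with three questions which the proof leaves untouched.

The pages served to localise the problem. Each of them has codimension at least
one, but it carries enough geodesics for a stable linear estimate. A general
simple metric has no totally geodesic submanifolds of dimension between $2$ and
$n-1$. It would be interesting to find another family of invariant sets of the
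geodesic flow which could play their role in Michel's conjecture.

Compactness of the support was used to obtain the conjugacy and to find the
first page. One may ask for which rates of decay of $g-g_0$ Theorem \ref{T1}
remains true.

Finally, there is a compact version of Theorem \ref{T1}: if a product of two
closed manifolds carries a metric without conjugate points, must this metric be
locally a product? Questions of this kind, with a torus factor, are discussed
in \cite{D}. Our argument does not apply to them, since there is no region in
which the metric is known in advance.

\end{document}
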